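\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ii}{\mathbf i}
\newcommand{\one}{\mathbf 1}
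\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Bulk universality for Macdonald-weighted lozenge tilings\\ and noncolliding walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study lozenge tilings weighted by products of Macdonald branching coefficients, in the regime $\mathsf q=\mathsf t^{\beta/2}\to1$. These are the general $\beta$ versions of uniform and $q^{\mathrm{volume}}$ tilings. For $\beta\ne2$ the lozenges interact at long range, and neither the Kasteleyn determinant nor the usual monotonicity in the boundary conditions is available.

We prove the analogue of the Cohn--Kenyon--Propp local statistics conjecture for every $\beta>0$. In an arbitrary domain, the tiling converges near each liquid point to a Gibbs measure which depends only on $\beta$ and on the slope of the limit shape. This is the only Gibbs measure with that slope, even if translation invariance is not assumed. We identify it with a stationary system of infinitely many noncolliding walks.

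As an application, we obtain the bulk limit of the noncolliding Macdonald walks with an absorbing wall, started from arbitrary initial data.
\end{abstract}

\section{Introduction}

This paper is about random lozenge tilings at an arbitrary value of the random matrix parameter $\beta$. Such tilings arise in two ways: as trajectories of \emph{noncolliding random walks}, and as \emph{Gibbs measures on stepped surfaces}.

\medskip

Bernoulli walks conditioned not to collide are a lattice form of the $\beta=2$ Dyson Brownian motion. Their bulk universality was proved by Gorin--Petrov \cite{GP}. Replacing Schur polynomials by Jack or Macdonald polynomials gives walks with general $\beta$, see Gorin--Shkolnikov \cite{GS}, Huang \cite{Hua}, and Gorin--Huang \cite{GoH}. Petrov \cite{Pet22} constructed such walks with an absorbing wall and two parameters $(\mathsf q,\mathsf t)$. For $\mathsf q=\mathsf t$ they are determinantal, and Petrov--Tikhonov \cite{PT} found their bulk limit for initial data made of finitely many packed clusters. They left the case $\mathsf q\neq\mathsf t$ open. They also stressed that the existing proofs of bulk universality depend on control of a correlation kernel, which was missing already for $q^{\mathrm{volume}}$ tilings of sawtooth polygons.

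For uniformly random tilings, Cohn--Kenyon--Propp \cite{CKP} described the limit shape by a variational principle and conjectured that the local statistics depend only on its slope. The limiting measures are unique by Sheffield \cite{She} and are given by the incomplete beta kernel \cite{OR,KOS}. The conjecture was verified for hexagons and sawtooth polygons \cite{BGR,Pet14}, and then by Aggarwal \cite{Agg} for uniform lozenge tilings of general simply connected domains. His proof combines the kernel of \cite{GP} with monotonicity in the boundary conditions.

For general $\beta$, the global and edge scales are much better understood than the bulk. Guionnet--Huang \cite{GuH} extended the variational principle to paths in a strip. Global fluctuations are studied in \cite{GoH,BGG}, and edge limits in \cite{GuH19,Xu,HXX}. In continuous space and at a single time, bulk universality is due to Bourgade--Erd\H os--Yau \cite{BEY}, and the limit was recently characterized in \cite{BH,Ass}. We know of no published lattice-scale bulk theorem for the two-dimensional models with general $\beta$, even in special domains.

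\medskip

We prove such a theorem for all $\beta>0$ and all boundary conditions. It is local: a measure which has the Gibbs property, up to a small error, in a large disc where the height function is almost planar must be close to a universal measure near the center. Neither a correlation kernel nor an integrable boundary is needed.

The argument rests on the fact that the Markov dynamics of the walks preserves order for every $\beta$, although the weights of tilings fail the FKG lattice condition. There are three steps.
\begin{enumerate}
\item A Gibbs measure can be compared with the walk by exchanging pieces of two surfaces at a subleading cost. This yields an approximate maximum principle, which carries flatness from the largest scale down to the lattice scale.
\item A flat Gibbs measure is itself a Markov chain of infinitely many walks. To see this, we delay one jump, let the resulting defect travel into the future, and remove it where its cost can be read off from the slope.
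\item There is only one such Markov chain with a given slope. Under a suitable coupling, a weighted $L^1$ distance between two of them is almost a supermartingale, and it has enough noise to reach zero.
\end{enumerate}

Several ingredients have well-known ancestors. The exchange of surfaces is an approximate form of cluster swapping \cite{She}. A multiscale local law is also the first step in \cite{Agg}. Our version follows Savin's improvement of flatness \cite{Sav}, with a planar level-set argument in the spirit of Serrin \cite{Ser}. Estimates along complex characteristics come from \cite{HL,Bou}, and the identities in Section~\ref{sub:macproof} are cases of the dynamical loop equation \cite{GoH}. The defect is a second class particle. Our use of it is related to the bijectivization of \cite{BP} and to worm algorithms \cite{PS}.

\subsection*{Outline}
Section~\ref{sec:model} contains the definitions and the theorems. Sections~\ref{sec:step} and~\ref{sec:char} give estimates for the homogeneous walk. Steps 3, 1, and 2 above are carried out in Sections~\ref{sec:unique}, \ref{sec:law}, and~\ref{sec:markov}, respectively. Section~\ref{sec:shapes} treats arbitrary domains and the Macdonald walks.

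\section{Model and main results}\label{sec:model}

\subsection{Noncolliding paths and their weights}

Fix $\theta=\beta/2>0$, and let $\Lambda$ be the closure of $\Z+\theta\Z$. Thus $\Lambda$ is a lattice for rational $\theta$, and $\Lambda=\R$ otherwise. A \emph{configuration} is a sequence $\ell=(\ell_i)$ in $\Lambda$, indexed by an interval of $\Z$, such that
\[
\ell_{i+1}-\ell_i\in\theta+\Z_{\ge0}.
\]
A \emph{trajectory} is a sequence of configurations with $\ell(t+1)=\ell(t)-e(t)$, where $e_i(t)\in\{0,1\}$. The paths $\ell_i(t)+(1-\theta)i$ are ordinary noncolliding lattice paths, so a trajectory encodes a lozenge tiling. As is customary for general $\beta$, we measure positions in the coordinates $\ell_i$. Trajectories which differ by a shift of labels are identified. Local convergence means convergence of each $\ell_i(t)$ after a suitable relabeling.

For $\mathsf t\in(0,1]$ put $[a]=(1-\mathsf t^a)/(1-\mathsf t)$, with $[a]=a$ at $\mathsf t=1$. The weight of a trajectory is
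\begin{equation}\label{eq:W}
W_{\mathsf t}(\ell)=\prod_t\ \prod_{\substack{i<j\\ e_i(t)=1,\ e_j(t)=0}}
\frac{[d+\theta]\,[d+1-\theta]}{[d]\,[d+1]}\bigg|_{d=\ell_j(t)-\ell_i(t)}.
\end{equation}
This is the product of the branching coefficients of Macdonald polynomials with $\mathsf q=\mathsf t^\theta$, the paths being columns of Young diagrams \cite{Pet22}. We write $W=W_1$ for the Jack weight. For $\theta=1$ all weights equal $1$. In general, each factor of $W$ is $\exp O(|i-j|^{-2})$.

The \emph{height function} $H(x,t)$ is continuous in $x$, has slope $1$ on the segments $[\ell_i(t),\ell_i(t)+\theta]$ and slope $0$ elsewhere, and satisfies $H(\ell_i(t),t)=\theta i$. We interpolate it linearly in $t$. Its scaling limits have gradients in the triangle $\mathcal T=\{0\le\partial_t\le\partial_x\le1\}$. For a \emph{complex slope} $\omega$ in the upper half-plane $\HH$, set
\[
L_\omega(x,t)=\frac{x\arg\omega+t\arg(1+\omega)}{\pi}.
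\]
The map $\omega\mapsto\nabla L_\omega$ is a diffeomorphism from $\HH$ onto the interior of $\mathcal T$. We write $\cB_R$ for the disc of radius $R$ about the origin of the $(x,t)$ plane, and $\osc$ for $\sup-\inf$.

\subsection{Gibbs measures and the local theorem}

A \emph{flip} raises one entry $\ell_i(t)$ by $1$, provided that the result is a trajectory. It multiplies $W$ by an absolutely convergent product, so the following definition applies also to infinitely many paths.

\begin{definition}
A law $\PP$ on trajectories is \emph{$\kappa$-Gibbs} in $U\subset\R^2$ if the following holds. Let $I$ be an interval of length less than $\theta$ with $I\times\{t\}\subset U$, and let $\varphi$ flip the particle lying in $I$ at time $t$. Then for every event $\mathcal A$ on which $\varphi$ is defined,
\[
e^{-\kappa}\,\PP(\varphi\mathcal A)\le\int_{\mathcal A}\frac{W(\varphi\ell)}{W(\ell)}\,d\PP\le e^{\kappa}\,\PP(\varphi\mathcal A).
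\]
A \emph{Gibbs measure} is a law which is $0$-Gibbs in $\R^2$.
\end{definition}

This property extends from flips to all finite modifications, with one factor $e^{\pm\kappa}$ per flip. Indeed, suppose that two trajectories differ by integers in finitely many entries. Their entrywise minimum is a trajectory, and it is joined to each of them by an increasing chain of flips: always raise a differing entry which maximizes $i-t-2(\ell_i(t)-\theta i)$.

\begin{theorem}\label{thm:gibbs}
For all $\theta>0$ and $\omega\in\HH$ there is exactly one Gibbs measure $\PP_\omega$ under which $R^{-1}\osc_{\cB_R}(H-L_\omega)\to0$ in probability as $R\to\infty$. It is invariant under translations by $\Lambda\times\Z$. Under $\PP_\omega$, the conditional law of $e(t)$ given the past is the $n\to\infty$ limit of the laws proportional to
\[
|\omega|^{e_{-n}+\dots+e_n}\prod_{-n\le i<j\le n}\Bigl(1+\theta\,\frac{e_i-e_j}{\ell_j(t)-\ell_i(t)}\Bigr).
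\]
\end{theorem}

For $\theta=1$, uniqueness identifies the holes of $\PP_\omega$ with the incomplete beta process. The next statement is our main result.

\begin{theorem}\label{thm:local}
Let $\theta>0$, $\omega\in\HH$, and $R_n\to\infty$. Let $\ell^{(n)}$ be random trajectories which are $\kappa_n$-Gibbs in $\cB_{R_n}$. Assume that
\[
\kappa_nR_n\to0,\qquad R_n^{-1}\osc_{\cB_{R_n}}(H^{(n)}-L_\omega)\to0\quad\text{in probability}.
\]
Then $\ell^{(n)}$ converges locally in distribution to $\PP_\omega$.
\end{theorem}

\subsection{Tilings of arbitrary domains}\label{sub:domains}

Fix $\tau_0>0$, $\gamma\ge0$, $\gamma'\in\R$, and any bounded open set $\mathfrak D\subset\R\times(0,\tau_0)$. For each $m$, let $\ell^0$ be a trajectory of $m$ paths in $[-Cm,Cm]$, with labels $0,\dots,m-1$ and times $0\le t\le\lceil\tau_0m\rceil$. It serves as the boundary condition. Assume that $m^{-1}H^0(m\,\cdot)\to\fh_0$ uniformly. On the trajectories with $H=H^0$ outside $m\mathfrak D$ at integer times, consider the measure
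\begin{equation}\label{eq:domain}
\operatorname{Prob}(\ell)\ \propto\ W_{\mathsf t}(\ell)\,\exp\Bigl(-\frac{\gamma'}m\sum_{i,t}\ell_i(t)\Bigr),\qquad \mathsf t=e^{-\gamma/m}.
\end{equation}
The second factor is the volume weight. Examples include Macdonald-weighted tilings of sawtooth polygons with any top row, and bridges between any two configurations, whose partition functions are principal specializations of skew Macdonald polynomials.

Let $\sigma(p,p')=\pi^{-1}\bigl(\mathrm L(\pi p')+\mathrm L(\pi(p-p'))+\mathrm L(\pi(1-p))\bigr)$ be the entropy of uniform tilings, where $\mathrm L(a)=-\int_0^a\log(2\sin u)\,du$. Let $\fh$ maximize
\begin{equation}\label{eq:var}
\mathcal E(\fh)=\iint_{\mathfrak D}\bigl(\sigma(\nabla\fh)+\gamma'\fh\bigr)
\end{equation}
among Lipschitz functions with gradient in $\mathcal T$ which equal $\fh_0$ outside $\mathfrak D$. A point of $\mathfrak D$ is \emph{liquid} if $\fh$ is $C^1$ near it, with gradient in the interior of $\mathcal T$.

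\begin{theorem}\label{thm:domain}
Let $(\xi,\tau)$ be any liquid point, and let $\nabla\fh(\xi,\tau)=\nabla L_\omega$. Take $x_m\in\Lambda$ and $t_m\in\Z$ with $(x_m,t_m)/m\to(\xi,\tau)$. Then, for every $\theta>0$, the trajectory $\ell(t_m+\cdot)-x_m$ under \eqref{eq:domain} converges locally in distribution to $\PP_\omega$.
\end{theorem}

\subsection{Noncolliding Macdonald walks}

Let $\mathsf t=e^{-\gamma/m}$ with $\gamma>0$, and let $\mathsf q=\mathsf t^\theta$. Take $\ell_i\in\theta i+\Z_{\ge0}$ for $0\le i<m$, and put $X_i=\mathsf t^{-\ell_i}$. In these coordinates the chain of \cite{Pet22} has transition probabilities
\begin{equation}\label{eq:mac}
\Upsilon_m(\ell,\ell-e)=\mathsf q^{-\binom m2}\prod_{i<j}\frac{\mathsf q^{e_j}X_j-\mathsf q^{e_i}X_i}{X_j-X_i}\ \prod_i\frac{(X_i-1)^{e_i}}{X_i}.
\end{equation}
For $\theta=1$ these are the noncolliding $q$-exchangeable walks of \cite{PT}. Assume only that $\ell(0)\subset[0,Cm]$ and $m^{-1}H(mx,0)\to\fh_0(x)$. Define
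\begin{equation}\label{eq:Y0}
\cY_0(Z)=(Z-1)\exp\Bigl(-\gamma\int\frac{Z\,d\fh_0(x)}{Z-e^{\gamma x}}\Bigr).
\end{equation}

\begin{theorem}\label{thm:mac}
Let $\xi,\tau>0$ be such that the equation
\begin{equation}\label{eq:omega}
e^{\gamma\tau}\omega=\cY_0\Bigl(e^{\gamma\xi}\,\frac{1+e^{\gamma\tau}\omega}{1+\omega}\Bigr)
\end{equation}
has a root $\omega\in\HH$. With $x_m,t_m$ as in Theorem~\ref{thm:domain}, the trajectory $\ell(t_m+\cdot)-x_m$ of the chain \eqref{eq:mac} converges locally in distribution to $\PP_\omega$.
\end{theorem}

\begin{remark}
For $\theta=1$ and packed clusters, \eqref{eq:omega} is the critical point equation of \cite{PT}, whose complex slope is our $-\overline\omega$. For $\theta\ne1$ we describe $\PP_\omega$ by its Gibbs and Markov properties. We do not obtain closed formulas for its correlation functions, or a rate of convergence.
\end{remark}

\subsection{Notation}
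Given $\omega$, we write
\[
\rho=\frac{\arg\omega}\pi,\qquad \Omega=\log\omega,\qquad v(M)=\frac{e^M}{1+e^M},\qquad v=v(\Omega)\in\HH.
\]
For $z\in\HH$ we write $\eta=\Im z$, and $\DD(z)$ is the closed disc of radius $\eta/2$ about $z$. The $k$th unit vector is $\one_k$, and $|e|=\sum e_i$. A prime on $\ell,e,H,M,D$ refers to a second configuration. Constants $c,C$ may depend on $\theta$ and, locally uniformly, on $\omega$.

\section{One step of the homogeneous walk}\label{sec:step}

\subsection{Definition}\label{sub:def}

Let $V$ be the Vandermonde product. For a configuration of $m$ particles and $b>0$, put
\begin{equation}\label{eq:nu}
w(\ell,e)=\frac{V(\ell-\theta e)}{V(\ell)}=\prod_{i<j}\Bigl(1+\theta\,\frac{e_i-e_j}{\ell_j-\ell_i}\Bigr),
\qquad \nu_\ell(e)=\frac{b^{|e|}w(\ell,e)}{(1+b)^m}.
\end{equation}
Let $S_i$ be the shift $\ell_i\mapsto\ell_i-\theta$. The operator $1+bS_i$ is triangular on polynomials, so $\prod_i(1+bS_i)V=(1+b)^mV$. Hence $\nu_\ell$ is a probability measure. It charges exactly the \emph{admissible} $e$, for which $\ell-e$ is a configuration. We call the Markov chain $\ell\mapsto\ell-e$ the \emph{walk}.

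Checking one pair at a time shows that $\prod_{0\le t<T}w(\ell(t),e(t))=W(\ell)\,\Xi(\ell(T))/\Xi(\ell(0))$, where $\Xi(\ell)=\prod_{i<j}\Gamma(\ell_j-\ell_i+1)/\Gamma(\ell_j-\ell_i+1-\theta)$. So the walk is $0$-Gibbs after its starting time.

The measure $\nu_\ell$ is a ferromagnetic Ising model. Up to one-site factors, a pair $i<j$ at distance $d>\theta$ has weight $e^{J_{ij}e_ie_j}$ with
\[
0\le J_{ij}=-\log(1-\theta^2/d^2)\le C|i-j|^{-2}.
\]
A pair at distance $\theta$ imposes $e_j\le e_i$. Therefore $\nu_\ell$ and its conditional laws satisfy the FKG inequality, and they are monotone in external fields and boundary spins.

\subsection{Coupling with one defect}

Let $\ell$ and $\ell'=\ell+\one_k$ be configurations, and let $x=\ell_k$. For given $(e_i)_{i\ne k}$, let $\mathsf c(e)$ be the weight $b^{|e|}w$ of the system without particle $k$. When $\mathsf c(e)>0$, define
\begin{equation}\label{eq:G}
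\begin{aligned}
G(z)&=\prod_{i\ne k,\ e_i=1}\Bigl(1+\frac\theta{z-\ell_i}\Bigr)=1+\sum_{i\ne k,\ e_i=1}\frac{g_i}{z-\ell_i},\\
\widetilde G(z)&=b\prod_{i\ne k,\ e_i=0}\Bigl(1-\frac\theta{z-\ell_i}\Bigr)=b-\sum_{i\ne k,\ e_i=0}\frac{\tilde g_i}{z-\ell_i}.
\end{aligned}
\end{equation}
The numbers $g_i,\tilde g_i$ are nonnegative because the particles are $\theta$-separated. If particle $k$ is placed at $y$, the weight $b^{|e|}w$ of the step is $\mathsf c\,G(y)$ for $e_k=0$ and $\mathsf c\,\widetilde G(y)$ for $e_k=1$.

\begin{lemma}\label{lem:defect}
The following weights of pairs $(e,e')$, divided by $(1+b)^m$, form a coupling of $\nu_\ell$ and $\nu_{\ell'}$:
\[
\begin{cases}
\mathsf c(e)\,G(x+1),& e'=e,\ e_k=0;\\
\mathsf c(e)\,\widetilde G(x),& e'=e,\ e_k=1;\\[2pt]
\dfrac{\mathsf c(e)\,g_i(e)}{(x-\ell_i)(x+1-\ell_i)},& e'=e+\one_k-\one_i,\ e_k=0,\ e_i=1.
\end{cases}
\]
Consequently, whenever $\ell\le\ell'$ differ by integers, the steps can be coupled so that $\ell-e\le\ell'-e'$.
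\end{lemma}

\begin{proof}
The weights are nonnegative, as no other particle lies in $(x-\theta,x+1+\theta)$. The first marginal is correct by the expansion \eqref{eq:G} of $G(x)-G(x+1)$. For the second marginal, expand $\widetilde G(x+1)-\widetilde G(x)$ and use
\[
\mathsf c(e)\,g_i(e)=\mathsf c(e-\one_i)\,\tilde g_i(e-\one_i).
\]
Both sides here equal $\theta\,\mathsf c\,G(\ell_i)\widetilde G(\ell_i)$, computed in the system without $i$ and $k$.

After the step the two configurations differ by $\one_k$ or $\one_i$. For the last claim, pass from $\ell$ to $\ell'$ by repeatedly raising the rightmost differing particle, and compose the couplings.
\end{proof}

\subsection{Mean and concentration}

Let $p_i=\E e_i$, and define
\[
M(z)=\log b+\sum_i\frac\theta{\ell_i-z},\qquad D(z)=\log(1+b)+\sum_i\frac{\theta p_i}{\ell_i-z}.
\]
For $\eta\ge\frac12$ and $k\ge2$ we have $\sum_i|z-\ell_i|^{-k}\le C\eta^{1-k}$. So $|\partial_zM|\le C/\eta$ and $|\partial_z^2M|\le C/\eta^2$. One step changes $M(z)$ by at most $C/\eta$, and the mean change is $D(z+1)-D(z)$. Also,
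\begin{equation}\label{eq:Y}
Y(z):=b\prod_i\Bigl(1-\frac\theta{z-\ell_i}\Bigr)\quad\text{satisfies}\quad \log Y(z)=M(z)+O(1/\eta),\quad 0<\arg Y<\pi,
\end{equation}
because $\arg Y(z)$ is the total angle under which the segments $[\ell_i,\ell_i+\theta]$ are seen from $z$.

\begin{lemma}\label{lem:mean}
Let $\cK$ be a compact subset of $\{0<\Im M<\pi\}$. Suppose that $M(z)\in\cK$ and $\eta\ge C$. The following bounds are uniform in $m$ and $b$.
\begin{enumerate}
\item[\rm(a)] $D(z)=\log(1+e^{M(z)})+O(1/\eta)$ and $\partial D(z)/\partial\log b=O(1)$.
\item[\rm(b)] Suppose that $|M-\Omega|,|M'-\Omega|\le\delta\le c$ on $\DD(z)$. Then for $|\zeta-z|\le|v|+1$,
\[
\bigl|(D-D')(\zeta)-v\cdot(M-M')(z)\bigr|\le C(\delta+\eta^{-1})\sup_{\DD(z)}|M-M'|+Ce^{-c\eta}.
\]
\item[\rm(c)] If $f_i$ are real and $|f_i|\le\eta|z-\ell_i|^{-2}$, then $\E\exp\bigl(\lambda\sum f_i(e_i-p_i)\bigr)\le e^{C\lambda^2/\eta}$ for all $\lambda\in\R$.
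\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=\frac12+\ii s$. For $|\arg y|<\pi$, the Fourier transform of $1/\cosh$ gives
\begin{equation}\label{eq:cosh}
\int_\R\frac{y^u\,ds}{2\cosh\pi s}=\frac y{1+y},\qquad \int_\R\frac{y^u\,ds}{2u\cosh\pi s}=\log(1+y).
\end{equation}
We have $p_i=V^{-1}\frac{bS_i}{1+bS_i}V$. Since $\log S_i$ is nilpotent on polynomials of bounded degree, the first formula applies with $y=bS_i$. Let $P(z)=\prod(z-\ell_i)$. Expanding $P(z-\theta u)/P(z)$ in partial fractions, we obtain the exact formula
\begin{equation}\label{eq:D}
D(z)=\int_\R\frac{b^uP(z-\theta u)}{P(z)}\,\frac{ds}{2u\cosh\pi s}.
\end{equation}
While $z-\theta u\in\HH$, the first fraction equals $e^{I(u)}$, where $I(u)=\int_0^uM(z-\theta a)\,da$.

We first bound the tails. Harnack's inequality for $\pi-\arg Y$ gives $\Im M(x+\ii y)\le\pi-c\eta/y$ for $y\ge\eta$ and $x=\Re z-\theta/2$. So for $s<0$ the first fraction in \eqref{eq:D} is at most $Ce^{\pi|s|}(1+\theta|s|/\eta)^{-c\eta}$ in modulus. The same holds for $s>0$, because $|P(x+\ii y)|$ increases with $|y|$. Thus for any fixed $c_0>0$, the range $|s|>c_0\eta$ contributes $O(e^{-c\eta})$ to $D$ and to its derivative in $\log b$.

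For $|s|\le c_0\eta$ we have $I(u)=uM(z)+O(|u|^2/\eta)$, and $|e^{uM(z)}|\le Ce^{(\pi-c)|s|}$. Taking $c_0$ small and using \eqref{eq:cosh} gives (a).

In (b), write $\mathsf m=\sup_{\DD(z)}|M-M'|$ and apply \eqref{eq:D} at $\zeta$. Both exponents are within $\delta|u|$ of $u\Omega$. By Cauchy's estimate, their difference is $u(M-M')(z)+O(|u|^2\mathsf m/\eta)$. Hence the two exponentials differ by
\[
u\,e^{u\Omega}(M-M')(z)+O\bigl((\delta+\eta^{-1})\,\mathsf m\,|u|^2e^{(\pi-c)|s|}\bigr),
\]
and the first formula in \eqref{eq:cosh} gives (b).

For (c), let $|\lambda|\le\eta$. The fields $\lambda f_i$ are bounded by $|\lambda|/\eta$. By monotonicity, the mean of $e_i$ under these fields lies between the values of $p_i$ for the parameters $be^{\pm|\lambda|/\eta}$. So the $\lambda$-derivative of the logarithm of the left side is bounded by the corresponding increment of $\theta^{-1}\Im D(z)$. By (a), this is at most $C|\lambda|/\eta$. For $|\lambda|>\eta$, use $\sum|f_i|\le C$.
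\end{proof}

\subsection{Infinitely many particles}

Let $\cX_\rho$ be the set of bi-infinite configurations with $\ell_i=\theta i/\rho+O(|i|^a)$ as $|i|\to\infty$, for some $a<1$. On $\cX_\rho$ we always take $b=|\omega|$. Sums and products are limits of their truncations to $|i|\le n$. Then $M(\ii R)\to\Omega$ as $R\to\infty$. The conditional odds of $e_i=1$ against $e_i=0$ under \eqref{eq:nu} converge, uniformly in admissible $e$, to
\begin{equation}\label{eq:odds}
O_i(e)=b\prod_{j\ne i}\Bigl(1-\frac{\theta}{\ell_i-\ell_j+\theta e_j}\Bigr)\in[0,\infty].
\end{equation}
We call $i$ \emph{free} if both values of $e_i$ are admissible, that is, if $0<O_i<\infty$.

\begin{lemma}\label{lem:inf}
For $\ell\in\cX_\rho$ there is exactly one law $\nu_\ell$ on admissible $e$ with the conditional odds \eqref{eq:odds}. It is the limit of the truncated laws \eqref{eq:nu}.
\end{lemma}

\begin{proof}
Call such a law a state. The admissible fillings of a finite set are connected by one-site changes, so all states have the same conditional laws in finite sets. These laws are continuous and monotone in the outside spins. Hence any limit point $\nu$ of the truncated laws is a state, and there are a largest and a smallest state $\nu^\pm$.

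Change the spins outside an interval $I$ from $e$ to $e'$. Suppose that at each end of $I$ the gap exceeds $\theta$ or the adjacent outside spin is unchanged. Then the conditional probabilities in $I$ change by at most a factor $e^{CU}$, where
\[
U=\sum_{j\notin I}|e_j-e'_j|\sum_{i\in I}|i-j|^{-2}.
\]
Since $\rho<1$, for large $R$ we can choose $[-R,R]\subset I\subset[-2R,2R]$ ending at gaps larger than $\theta$. Then $U\le C\log R$, so on $I$ the states $\nu^\pm$ have density at most $R^C$ with respect to $\nu$. By Lemma~\ref{lem:mean}(c) at $z=\ii R$, the sum $\sum_{|i|\le R}e_i$ has Gaussian tails on the scale $\sqrt R$ under $\nu$. Therefore
\[
\sum_{|i|\le R}\bigl(\nu^+(e_i)-\nu^-(e_i)\bigr)\le CR^{2/3}.
\]
Now couple $\nu^+$ and $\nu^-$ monotonically, and take $I=[-k,k]$ with $k$ uniform in $[R,2R]$. The last bound gives $\E U\le CR^{-1/3}\log R$. When $U<1$ the adjacent outside spins agree. So the two conditional laws in $I$ are close in total variation with probability tending to one, and $\nu^+=\nu^-$.
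\end{proof}

This defines the walk on $\cX_\rho$. The monotone coupling and Lemma~\ref{lem:mean} pass to the limit. We use only $\Im D$ and $\partial_zD$, which are given by uniformly convergent sums. All couplings are chosen to depend measurably on the configurations.

\begin{lemma}\label{lem:ell}
There are $K_1,\delta_1>0$ with the following property. Let $\ell\in\cX_\rho$ and $R\ge C$. Suppose that $|M(x+aK_1R+\ii R)-\Omega|\le\delta_1$ for $a=-1,1,3$. Then the first particle $\ell_j\ge x$ satisfies $\ell_j\le x+2K_1R$, and
\[
\mathsf v_j:=\E\operatorname{Var}(e_j\mid e_i,\ i\ne j)\ge R^{-CR}.
\]
\end{lemma}

\begin{proof}
A \emph{block} is a maximal string of particles with gaps $\theta$. If $(y-K_1R,y+K_1R)$ contains no particle, then $\Im M(y+\ii R)\le C/K_1$. If it is covered by a block, then $\Im M(y+\ii R)\ge\pi-C/K_1-C/R$. For large $K_1$ and small $\delta_1$, it follows that $\ell_j\le x+2K_1R$ and that the block of $j$ lies in $[x-2K_1R,x+4K_1R]$.

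Let $i$ be a free site of this block. Compare $\log O_i$ with $\Re M(x+K_1R+\ii R)$ term by term. The terms with index $i'$ differ by $O(|i-i'|^{-1})$, and by $O(R|i-i'|^{-2})$ when $|i-i'|\ge CR$. Hence $R^{-C}\le O_i\le R^C$. The admissible fillings of the block form a chain of length at most $CR$. So each of them has conditional probability at least $R^{-CR}$, and two of them differ only at $j$.
\end{proof}

\section{Analysis along characteristics}\label{sec:char}

\subsection{Local law for the walk}

Consider a finite or infinite walk with a deterministic initial configuration. We write $M_t$ for the function $M$ of $\ell(t)$.

\begin{lemma}\label{lem:char}
Let $\cK$ be as in Lemma~\ref{lem:mean}, and let $M_0(\zeta)\in\cK$. Suppose that $z=\zeta-t\,v(M_0(\zeta))$ has $\eta=\Im z\ge\frac12$. Then for $\delta\le c$,
\[
\PP\bigl(|M_t(z)-M_0(\zeta)|>\delta\bigr)\le C\exp\bigl(-c\,(\eta/\Im\zeta)^C\delta^2\eta^2\bigr).
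\]
\end{lemma}

\begin{proof}
We may assume that $\eta$ is large. Put $\zeta_s=\zeta-s\,v(M_0(\zeta))$, $\eta_s=\Im\zeta_s$, and $y_s=M_s(\zeta_s)-M_0(\zeta)$. Stop when $|y_s|>\delta$. Lemma~\ref{lem:mean}(a) and Cauchy's estimate give $\partial_zD=v(M)\partial_zM+O(\eta_s^{-2})$ near $\zeta_s$. So the drift of $y_s$ is
\[
\bigl(v(M_s(\zeta_s))-v(M_0(\zeta))\bigr)\partial_zM_s(\zeta_s)+O(\eta_s^{-2})=O\bigl(|y_s|\eta_s^{-1}+\eta_s^{-2}\bigr).
\]
By Lemma~\ref{lem:mean}(c), the martingale increments are sub-Gaussian with variances $C\eta_s^{-3}$. These sum to at most $C\eta^{-2}$. By Gronwall's inequality, $\max|y_s|$ is at most $C(\Im\zeta/\eta)^C$ times the sum of $1/\eta$ and the maximal modulus of the martingale. The exponential maximal inequality finishes the proof.
\end{proof}

Put $\Delta_t(z)=\sup_{\DD(z)}|M_t-\Omega|$.

\begin{lemma}\label{lem:cone}
Let $\eta\ge1$ and $\Delta_0(z+tv)\le\delta\le c$. For every $\alpha\in(0,1)$ and $p\ge1$, with constants depending on them,
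\begin{equation}\label{eq:cone}
\PP\bigl(\Delta_t(z)>\delta+C\eta^{-\alpha}\bigr)\le C\exp(-c\eta^{2-2\alpha}),\qquad \|\Delta_t(z)\|_p\le C.
\end{equation}
\end{lemma}

\begin{proof}
First let $t\le\eta$. For $z'\in\DD(z)$, the map $\zeta\mapsto z'+t\,v(M_0(\zeta))$ sends $\DD(z+tv)$ into itself, so it has a fixed point. Apply Lemma~\ref{lem:char} at these fixed points, with $z'$ running over a net of mesh $\eta^{1-\alpha}$. Together with $|\partial_zM|\le C/\eta$, this gives the first bound.

For general $t$, cut the segment from $z+tv$ to $z$ into pieces of this kind, with geometrically decreasing heights $\eta_k$. The errors and the probabilities are summable. Along each piece $\Delta$ grows by at most a deterministic constant. So if the first piece on which the bound fails has height $\eta_k$, then $\Delta_t(z)\le C+C\log(\eta_k/\eta)$. This gives the moment bound.
\end{proof}

\subsection{Transport of heights}

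Let $h(x)=\theta i$ for $\ell_{i-1}<x\le\ell_i$, so that $|h-H|\le\theta$. Let $\cH$ be the Poisson integral of $h$ in $\HH$. Then $d\cH=\pi^{-1}\Im\bigl((M-\log b)\,dz\bigr)$. One step increases $\cH(z)$ by
\begin{equation}\label{eq:dH}
\frac\theta\pi\sum_ie_i\int_0^1\frac{\eta\,da}{|z+a-\ell_i|^2},\qquad\text{which has mean}\quad\frac1\pi\int_0^1\Im D(z+a)\,da.
\end{equation}
For $z=x+\ii\eta$ with $\eta\ge1$, we also have
\begin{equation}\label{eq:hH}
\bigl|h(x)-\cH(z)+\pi^{-1}\eta\Re(M(z)-\log b)\bigr|\le C\eta.
\end{equation}
Indeed, a particle at distance $d$ from $x$ contributes $O(\min(1,\eta^3/d^3))$ to the left side.

On $\cX_\rho$ we apply these formulas to differences. For two labeled configurations, let $N=h-h'$. Let $B$ and $A$ be the Poisson integrals of $N$ and $|N|$, respectively. Then
\begin{equation}\label{eq:MA}
|M(z)-M'(z)|=\Bigl|\int\frac{N(x)\,dx}{(x-z)^2}\Bigr|\le\frac{\pi A(z)}\eta.
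\end{equation}

\begin{proposition}\label{prop:transport}
Consider two walks on $\cX_\rho$, both Markov with respect to a common filtration. Let $z_{s+1}=z_s-v$ and $\eta_s=\Im z_s\ge1$. Suppose that at each point $(s,z_s)$ both walks satisfy \eqref{eq:cone} with $\alpha=\frac34$ and $\delta\le C\eta_s^{-3/4}$. Write
\[
B_{s+1}(z_{s+1})-B_s(z_s)=\xi_{s+1}+r_s,
\]
where $\xi_{s+1}$ is a martingale difference and $r_s$ is the conditional mean. Then for all $p$,
\[
\|\xi_{s+1}\|_p\le C_p\eta_s^{-1/2},\qquad \|r_s\|_p\le C_p\eta_s^{-3/2},\qquad
\E|r_s|\le C\eta_s^{-7/4}\,\E A_s(z_s)+C\eta_s^{-10}.
\]
\end{proposition}

\begin{proof}
We always have $|\xi_{s+1}|\le C$ and $|r_s|\le C(1+\Delta_s(z_s)+\Delta'_s(z_s))$. By \eqref{eq:cone}, we may therefore assume that $\eta_s$ is large and work on the event $\Delta_s,\Delta'_s\le C\eta_s^{-3/4}$. There Lemma~\ref{lem:mean}(c) bounds $\xi_{s+1}$.

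Put $\mathsf m=\sup_{\DD(z_s)}|M_s-M'_s|$. Moving from $z_s$ to $z_{s+1}$ changes $B_s$ by
\[
-\pi^{-1}\Im\bigl(v\cdot(M_s-M'_s)(z_s)\bigr)+O(\mathsf m/\eta_s).
\]
By \eqref{eq:dH} and Lemma~\ref{lem:mean}(b), the mean effect of the step cancels the main term. Thus $|r_s|\le C\eta_s^{-3/4}\mathsf m+Ce^{-c\eta_s}$. Finally, $\mathsf m\le C\eta_s^{-3/4}$, and $\mathsf m\le CA_s(z_s)/\eta_s$ by \eqref{eq:MA} and Harnack's inequality.
\end{proof}

\subsection{Walks with a prescribed profile}

Fix a compact set of slopes $\omega$ and a number $\mathsf A\ge1$. A \emph{test profile} with parameters $(R,\eps,\mathsf A)$ is a function
\begin{equation}\label{eq:phi}
\phi(x,t)=L_\omega(x,t)+\eps R\,\Im f\Bigl(\frac{x+tv}R\Bigr)+\mathrm{const},
\end{equation}
where $f$ is a complex polynomial of degree at most $2$ with coefficients bounded by $\mathsf A$.

\begin{lemma}\label{lem:profile}
There are $C_1$, independent of $\mathsf A$, and $\eps_0(\mathsf A)>0$ such that the following holds for $R^{-1/C_1}\le\eps\le\eps_0$. For each test profile and each prescribed value of $\ell_i-\theta i\in\Lambda/\Z$, there is a finite walk, started at time $t_0=-\lceil3R\rceil$, with
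\[
\PP\bigl(\sup\nolimits_{\cB_{2R}}|H-\phi|>\eps R/\mathsf A\bigr)\le\exp(-\eps^{C_1}R^2).
\]
\end{lemma}

\begin{proof}
Here the $O(\cdot)$ terms may depend on $\mathsf A$. Define $F$ by $F(0)=f(0)$ and $F'(\zeta)=f'(\zeta/(1-\ii\zeta/Q))$. Then $F'$ is bounded on $\{\Im\zeta>-Q/2\}$ and holomorphic at infinity. Let $\tilde\phi$ be \eqref{eq:phi} with $F$ in place of $f$. For $Q=Q(\mathsf A)$ large, $|\tilde\phi-\phi|\le\eps R/(2\mathsf A)$ on $\cB_{2R}$.

Take the solutions of $\tilde\phi(x,t_0)=\theta i$ in $[-R^2,R^2]$, and round them down to the prescribed classes modulo $\Z$. This is the initial configuration. Take $\log b=\log|\omega|+\pi\eps\Re F'(\infty)$. For $|z|\le CR$ and $\Im z\ge\eps^2R$, the Schwarz formula gives
\begin{equation}\label{eq:lin}
M_t(z)=\Omega+\pi\eps F'\Bigl(\frac{z+tv}R\Bigr)+O(\eps^2)
\end{equation}
at $t=t_0$.

Now let $z=x+\ii\eps^2R$ with integer $|x|\le3R$, and let $t_0\le t\le3R$. The equation $\zeta=z+(t-t_0)v(M_{t_0}(\zeta))$ has a solution $\zeta=z+(t-t_0)(v+O(\eps))$. By Lemma~\ref{lem:char}, \eqref{eq:lin} holds at all these $(z,t)$ outside an event of probability $CR^2\exp(-c\eps^CR^2)$. As long as it holds, Lemma~\ref{lem:mean}(a) shows that the mean in \eqref{eq:dH} is
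\[
\pi^{-1}\arg(1+e^{M_t(z)})+O(\eps^2)=\partial_t\tilde\phi(x,t)+O(\eps^2).
\]
By Lemma~\ref{lem:mean}(c), the martingale part of $\cH_t(z)$ exceeds $\eps^2R$ with probability at most $2\exp(-c\eps^6R^2)$. Using \eqref{eq:hH} at times $t_0$ and $t$, we get $H=\tilde\phi+O(\eps^2R)$ on $\cB_{2R}$.
\end{proof}

\section{Uniqueness of the infinite walk}\label{sec:unique}

A \emph{two-sided walk} of slope $\omega$ is a Markov chain $(\ell(t))_{t\in\Z}$ on $\cX_\rho$ with steps $\nu_\ell$, such that $\Delta_t(z)\to0$ in probability as $\Im z\to\infty$, uniformly in $t$ and $\Re z$. It is not assumed to be stationary.

\begin{proposition}\label{prop:unique}
For each $\omega$ there is at most one law of a two-sided walk.
\end{proposition}

\subsection{A priori bounds}

Starting Lemma~\ref{lem:cone} in the remote past, we see that a two-sided walk satisfies \eqref{eq:cone} with $\delta=0$ at all points. For two independent two-sided walks we claim that
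\begin{equation}\label{eq:log}
\E|N_t(x)-N_t(0)|\le C\sqrt{\log(2+|x|)}.
\end{equation}
By \eqref{eq:hH}, we may replace $N_t(x)-N_t(0)$ by $B_t(x+\ii)-B_t(\ii)$. Follow both points back for $s=\lceil(2+|x|)^2\rceil$ steps and apply Proposition~\ref{prop:transport}. The drifts sum to $O(1)$, and the martingales have variance $O(\log s)$. At the start, the two values of $B$ differ by $O(|x|s^{-3/4})$ in mean. This proves \eqref{eq:log}.

Call a configuration \emph{$T$-regular} if $|M-\Omega|\le T^{-3/4}$ on $\{|z|\le K_2T,\ \Im z\ge T/K_2\}$. The constant $K_2$ is so large that this set contains $\DD(\zeta)$ for the starting points $\zeta$ of all characteristics used below. By \eqref{eq:cone} with $\alpha=\frac45$, a two-sided walk is $T$-regular at a given time with probability at least $1-C\exp(-cT^{2/5})$. The same is true simultaneously for its translates by at most $1$.

\subsection{Coupling on one dyadic scale}

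\begin{lemma}\label{lem:block}
Let $n$ be large, and let $T\in[2^n,2^{2n}]$ be a power of $2$. Let $\ell,\ell'\in\cX_\rho$ be $T$-regular and differ by integers. Suppose that $A:=A(Tv)\in[n^{-1/100},n]$, and put $\hat a=\min(1,A/\sqrt n)$. Then the walks from $\ell$ and $\ell'$ can be coupled so that $A_{T/2}(Tv/2)\le A+X$, where
\[
|\E X|\le CT^{-1/2},\qquad \|X\|_p\le C_p,\qquad \E X^2\ge c\,\hat a^{3/2}.
\]
\end{lemma}

\begin{proof}
\emph{The coupling.} Start a third walk from $\check\ell=\ell\wedge\ell'$. By \eqref{eq:MA}, $\check\ell$ is $T$-regular with the bound $2T^{-3/4}$. So Lemma~\ref{lem:cone} and Proposition~\ref{prop:transport} apply to all three walks. In this proof let $N=\check h-h$ and $N'=\check h-h'$, with Poisson integrals $B$ and $B'$. Then $A=B_0(Tv)+B'_0(Tv)$, and we may assume $B_0(Tv)\ge A/2$.

At each step, first couple the three walks so that $\check\ell$ stays to the left of $\ell$ and $\ell'$. Then resample the spins $e_i$ of the walk $\ell$ in the set
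\[
S_t=\{i:\ \ell_i(t)>\check\ell_i(t),\ |\ell_i(t)|\le2T\}
\]
from their conditional law under $\nu_{\ell(t)}$. This preserves the marginals and the order. Put $X=(B_{T/2}+B'_{T/2})(Tv/2)-A$. Then $A_{T/2}(Tv/2)\le A+X$.

By Proposition~\ref{prop:transport} with $z_t=(T-t)v$, the variable $X$ is a sum of martingale differences up to an error $O(T^{-1/2})$ in every $L^p$. With Burkholder's inequality, this gives the first two bounds. The resampled spins enter the martingale difference with coefficients of one sign and of size at least $c/T$. By the FKG inequality, its conditional variance is at least $cT^{-2}\sum_{j\in S_t}\mathsf v_j$. It remains to prove
\begin{equation}\label{eq:noise}
\E\sum_{j\in S_t}\mathsf v_j\ge cT\hat a^{3/2},\qquad T/4\le t<T/2.
\end{equation}

\emph{The size of the disagreement set.} Let $x$ be uniform in $[-T,T]$ and independent of the walks. For fixed $\eps\in(0,1]$ we have
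\[
\E B_t(\ii\eps T)=B_0(\ii\eps T+tv)+O((\eps T)^{-1/2}).
\]
By Harnack's inequality this lies in $[cA,CA]$, with $c,C$ independent of $\eps$. Integrate $N_t\ge0$ against the inequality
\[
\frac{\eps T}{y^2+\eps^2T^2}\le\frac{\one_{|y|\le T}}{\eps T}+\frac{2\eps T}{y^2+T^2}
\]
and take $\eps$ small. This gives $\E N_t(x)\ge cA$. On the other hand, \eqref{eq:hH} and Proposition~\ref{prop:transport}, along the characteristic ending at $x+\ii$, give $\|N_t(x)\|_4\le C(A+\sqrt n)$. By H\"older's inequality, $\PP(N_t(x)>0)\ge c\,\hat a^{4/3}$.

Take $R=C_2(1+\log(1/\hat a))^{2/3}$. By \eqref{eq:cone} with $\alpha=\frac14$, the hypothesis of Lemma~\ref{lem:ell} fails at $x$ with probability at most $C\exp(-cR^{3/2})$. For large $C_2$, it therefore holds together with $N_t(x)>0$ with probability at least $c\,\hat a^{4/3}$. On this event the first particle $\ell_j\ge x$ belongs to $S_t$, and $\mathsf v_j\ge R^{-CR}\ge c\,\hat a^{1/12}$. Each $j$ arises from a set of $x$ of length at most $CR\le C\hat a^{-1/12}$. This proves \eqref{eq:noise}.
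\end{proof}

\subsection{Proof of Proposition~\ref{prop:unique}}

\emph{Step 1. Initial matching.} Fix $\eps_1\in(0,1)$, and let $n$ be large. Run two given two-sided walks independently until time $-2^{2n}$, and label them so that $N(0)=0$ at this time. By the definition of $\Lambda$, we can shift the labels of $\ell'$ by at most $C(\eps_1)$ and translate it by at most $\eps_1$ so that the differences $\ell_i-\ell_i'$ become integers.

Put $T_k=2^{2n-k}$ and $a_k=A_{-T_k}(T_kv)/\sqrt n$. By \eqref{eq:log}, $\E a_0\le C$ for large $n$, with $C$ independent of $\eps_1$. Apply Lemma~\ref{lem:block} successively between the times $-T_k$ and $-T_{k+1}$. Stop with \emph{success} when both configurations are $T_k$-regular and $a_k\sqrt n<n^{-1/100}$. Stop also when one of them is not $T_k$-regular, when $a_k>\sqrt n$, or when $k=n$.

\emph{Step 2. Success has positive probability.} Let $\psi(a)=a^{1/8}+a$ and $f=e^{-K\psi}$, with $K$ a large constant. The function $f$ is convex and decreasing, and $f''\ge K^2(\psi')^2f$. The right side of this inequality is decreasing. Put $y=n^{-49/100}$. Before the stopping time, $a=a_k\ge n^{-51/100}$. For large $n$ we then have
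\[
f(a+y)\ge\tfrac12f(a),\qquad \psi'(a+y)^2\,\hat a^{3/2}\ge c,\qquad \E\bigl[X^2;\,|X|\le y\sqrt n\bigr]\ge c\,\hat a^{3/2}.
\]
The first bound uses subadditivity of $\psi$. The second is clear for $a\ge y$, and for $a<y$ it follows from $\frac74\cdot49>\frac32\cdot51$. The third uses the moment bounds on $X$. Taylor's formula now gives, conditionally on the past,
\[
\E f(a_{k+1})\ge\E f(a_k+X/\sqrt n)\ge(1+cK^2/n)f(a_k),
\]
since the linear term is $O(Kn2^{-n/2})f(a_k)$. By optional stopping and Jensen's inequality,
\[
e^{-CK}\le\E f(a_0)\le\PP(\text{success})+e^{-cK^2}+o(1).
\]
Fixing $K$ large, we get $\PP(\text{success})\ge c_*>0$, with $c_*$ independent of $\eps_1$ and of large $n$.

\emph{Step 3. After success.} From the time of success, run $\ell$, $\ell'$, and a walk started from $\ell\wedge\ell'$ in a monotone coupling. Fix $\eta$, and let $|t|\le\eta$. For each of the two ordered pairs we have $A=B$. So the last bound of Proposition~\ref{prop:transport} and Gronwall's inequality give
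\[
\E B_t(\ii\eta)\le C(n^{-1/100}+\eta^{-9}).
\]
A disagreement in $[-\eta,\eta]$ forces $B_t(\ii\eta)\ge c/\eta$. So, given success, the two trajectories agree in $[-\eta,\eta]^2$ except with probability $C\eta^2n^{-1/100}+C\eta^{-7}$.

Let $n\to\infty$, then $\eta\to\infty$ and $\eps_1\to0$. Take a weak limit of the couplings in the compact space of point configurations. For trajectories in $\cX_\rho$, the point configuration determines the trajectory. We obtain a coupling of the two original laws in which the trajectories are equal with probability at least $c_*$. Thus no two two-sided walks of slope $\omega$ are mutually singular.

\emph{Step 4. Conclusion.} Suppose that $\PP\ne\PP'$ are two such laws. They have the same conditional law of the future given the past. So $d\PP/d(\PP+\PP')$ is measurable with respect to the past of every time $t$. Hence the normalized measures $(\PP-\PP')^+$ and $(\PP-\PP')^-$ are again two-sided walks of slope $\omega$. They are mutually singular, a contradiction.\qed

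\section{Local law for Gibbs measures}\label{sec:law}

\subsection{Exchanging two surfaces}

\begin{lemma}\label{lem:swap}
Let $\ell,\ell'$ be trajectories which differ by integers, let $U\subset\cB_R$ be open, and let $C\le K\le R$. Suppose that $H\le H'-3K$ on $\partial U$. For an integer $0\le k\le K$, let $H^k$ be the height function of $\ell'+k$, and put
\[
J_k=\{(i,t):\ (\ell_i(t),t)\in U,\ \ell_i(t)<\ell'_i(t)+k\}.
\]
Exchanging the entries of $\ell$ and $\ell'+k$ on $J_k$ produces two trajectories. At integer times their heights are $H\wedge H^k$ and $H\vee H^k$ in $U$, and are unchanged outside $U$. For some $k$, the set $J_k\subset\Z^2$ has at most $CR^2/K$ boundary edges, and the product of the two weights $W$ changes by a factor $\exp O(R^2K^{-1}\log R)$.

The analogous statement holds with the inequalities reversed and $k$ replaced by $-k$.
\end{lemma}

\begin{proof}
Missing particles are placed at $\pm\infty$. We have $H\le H^k-2K$ on $\partial U$. So the set $\{H\ge H^k-\theta\}$ stays at distance $cK$ from $\partial U$. If $\ell_i(t)<\ell_i'(t)+k$, this set contains the segment $[\ell_i(t),\ell_i'(t)+k+\theta]$. If the same inequality holds also for $i+1$, the set contains $[\ell_i(t),\ell_{i+1}(t)]$. Therefore $J_k$ is a union of connected components of $\{\ell<\ell'+k\}\subset\Z^2$, and the exchanged particles stay in $U$. On $J_k$ and its neighbors, the exchange amounts to taking the entrywise maximum and minimum. This proves the first claims.

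An edge of $\Z^2$ can be a boundary edge of $J_k$ only if $k$ lies between the values of $\ell-\ell'$ at its ends. Along a time edge these values differ by at most $1$. Along a space edge they differ by at most the sum of two gaps. In each row the relevant gaps sum to at most $CR$, apart from two extreme edges, each counted at most $K+1$ times. So the total number of boundary edges over all $k$ is at most $CR^2$, and some $k$ has at most $CR^2/K$ of them.

A factor of \eqref{eq:W} depends on the four entries with labels $i,j$ and times $t,t+1$. Its product over the two trajectories is unchanged if all four or none of them lie in $J_k$. The other factors are $\exp O(|i-j|^{-2})$, and they contribute $O(\log R)$ per boundary edge to the exponent.
\end{proof}

Put $\mu=1/(2C_1+4)$, with $C_1$ from Lemma~\ref{lem:profile}.

\begin{lemma}\label{lem:max}
Let $\ell$ be $\kappa$-Gibbs in $\cB_{2R}$. Let $\eps\ge R^{-\mu}+(\kappa R)^\mu$ be small enough in terms of $\mathsf A$. With probability at least $1-e^{-R}$, for all test profiles \eqref{eq:phi}, all open $U\subset\cB_R$, and both signs,
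\[
\sup_U\pm(H-\phi)\le\sup_{\partial U}\pm(H-\phi)+\eps R/\mathsf A.
\]
\end{lemma}

\begin{proof}
Label $\ell$ so that $H(0,-\lceil R\rceil)\in[0,\theta)$, and condition on $\ell_i-\theta i$ modulo $\Z$. Flips in $\cB_R$ affect neither choice. Put $K=\eps R/(20\mathsf A)$, and consider the sign $+$. If the inequality fails, then for some $\phi$ in a deterministic net of $R^C$ test profiles and some $U$,
\begin{equation}\label{eq:viol}
H\le\phi-4K\ \text{ on }\partial U,\qquad H\ge\phi+10K\ \text{ somewhere in }U.
\end{equation}

Fix $\phi$. By Lemma~\ref{lem:profile} there is an independent walk $\ell'$, differing from $\ell$ by integers, for which the event $\sup_{\cB_{2R}}|H'-\phi|\le K$ fails with probability at most $\exp(-\eps^{C_1}R^2)$. When this event and \eqref{eq:viol} both hold, apply Lemma~\ref{lem:swap}. After the exchange, the event fails for the new $\ell'$.

The set $J_k$ lies in a fixed box of side $CR$ and is determined by its boundary. So there are at most $\exp(CR^2K^{-1}\log R)$ possible pairs $(k,J_k)$. For a fixed pair the exchange is injective and uses at most $CR^3$ flips. By the Gibbs properties of $\ell$ and $\ell'$, the probability of \eqref{eq:viol} is at most
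\[
2\exp\bigl(CR^2K^{-1}\log R+C\kappa R^3-\eps^{C_1}R^2\bigr).
\]
By the choice of $\mu$, this is at most $e^{-2R}$. Sum over the net. The sign $-$ is treated in the same way.
\end{proof}

\subsection{Harmonic approximation}

\begin{lemma}\label{lem:harm}
For every $\delta>0$ there is $n$ with the following property. Let $u$ be continuous on the closed unit disc, with $|u|\le1$. Suppose that
\[
\sup_U\pm(u-p)\le\sup_{\partial U}\pm(u-p)+1/n
\]
for all open $U$ in the disc and all harmonic polynomials $p$ of degree at most $2$ with coefficients bounded by $n$. Then on the disc of radius $\frac12$, $u$ is within $\delta$ of a harmonic function bounded by $1$.
\end{lemma}

\begin{proof}
Let $u_n$ satisfy the hypothesis with $n\to\infty$. We show that a subsequence converges locally uniformly to a harmonic function.

\emph{Comparison with other harmonic functions.} Let $\Psi_n$ be harmonic in an open set $V_n$ and continuous on its closure. Suppose that its germ at each point of $V_n$ extends, with a uniform bound, to a disc of fixed radius. We claim that
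\begin{equation}\label{eq:comp}
\sup_{V_n}(\pm u_n-\Psi_n)\le\sup_{\partial V_n}(\pm u_n-\Psi_n)+o(1).
\end{equation}
Suppose that the left side exceeds the supremum over the boundary by $3a>0$. Then $g=\pm u_n-\Psi_n+a|\zeta|^2$ has a maximum at some $\zeta_*\in V_n$, which exceeds its boundary values by at least $2a$. Let $U$ be the component of $V_n\cap\{|\zeta-\zeta_*|<r\}$ containing $\zeta_*$. On $\overline U$,
\[
g=\pm u_n-p+a|\zeta-\zeta_*|^2+O(r^3),
\]
where $p$ is a harmonic quadratic with bounded coefficients. For small fixed $r$, the value of $\pm u_n-p$ at $\zeta_*$ exceeds its supremum over $\partial U$ by $ar^2/2$. For large $n$ this contradicts the hypothesis.

\emph{Equicontinuity.} Fix $r>0$, and take points $\zeta_n$ with $|\zeta_n|<1-r$. By the hypothesis with $p=0$, a simple arc on which $u_n>u_n(\zeta_n)-2/n$ joins $\zeta_n$ to the circle $|\zeta-\zeta_n|=r$ inside this circle. Off the arc, choose a branch of $\Theta=1+\log\frac r{\zeta-\zeta_n}$ with $|\Im\Theta|\le3\pi$ on the circle. For fixed large $d$, put
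\[
V_n=\{u_n<u_n(\zeta_n)-3/n\}\cap\{re^{-d^2}<|\zeta-\zeta_n|<r\},\qquad
\Psi_n=C\Re\frac1\Theta+\frac{2\Re\Theta}{d^2}.
\]
Then $\Psi_n\ge0$, and $\Psi_n\ge2$ on both circles if the absolute constant $C$ is large. By \eqref{eq:comp}, $u_n(\zeta_n)-u_n\le\Psi_n+o(1)$ in $V_n$. In particular,
\[
u_n(\zeta_n)-u_n\le C/d+o(1)
\]
on the circle $|\zeta-\zeta_n|=re^{-d}$. By the hypothesis with $p=0$, this holds also inside that circle. Since the $\zeta_n$ are arbitrary, the sequence is locally equicontinuous.

By \eqref{eq:comp}, any limit satisfies the comparison principle with all harmonic polynomials in all discs. So it is harmonic.
\end{proof}

\subsection{Descent to the lattice scale}

\begin{proposition}\label{prop:law}
The sequence in Theorem~\ref{thm:local} is tight. Each limit point is a Gibbs measure $\PP$ such that, for all $(x,t)$ and $R\ge1$,
\begin{equation}\label{eq:LL}
\PP\bigl(\osc_{(x,t)+\cB_R}(H-L_\omega)>CR^{1-\mu}\bigr)\le Ce^{-R}.
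\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\osc_{\cB_R}(H-L_{\omega'})\le\eps R$ for some $\omega'$ near $\omega$, and that the event of Lemma~\ref{lem:max} holds. Apply Lemma~\ref{lem:harm} to $(H-L_{\omega'}-\mathrm{const})/(\eps R)$, in a coordinate proportional to $(x+t\,v(\log\omega'))/R$. A harmonic function bounded by $1$ is within $Cr^2$ of an affine function on the disc of radius $r$. Choosing first $r$ small and then $\mathsf A$ large, we obtain
\begin{equation}\label{eq:improve}
\osc_{\cB_{rR}}(H-L_{\omega''})\le r^{1/2}\eps\cdot rR\qquad\text{for some $\omega''$ with }|\omega''-\omega'|\le C\eps.
\end{equation}

Fix a center $(x,t)$ and a small $\delta>0$. Put $R_*=R_n/4$ and $\eps(R)=\delta(R/R_*)^\mu+R^{-\mu}$. For large $n$, Lemma~\ref{lem:max} applies with $\eps=\eps(R)$ for all $C\le R\le R_*$. Also $\eps(rR)\ge r^{1/2}\eps(R)$. The flatness assumption holds at $R=R_*$ with probability $1-o(1)$, and we iterate \eqref{eq:improve}. The changes of slope and the failure probabilities are summable. Thus
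\[
\PP\bigl(\osc_{(x,t)+\cB_R}(H^{(n)}-L_\omega)>C(\delta+R^{-\mu})R\bigr)\le Ce^{-R}+o(1).
\]
With labels chosen so that $H^{(n)}(0,0)\in[0,\theta)$, this gives tightness of each $\ell_i^{(n)}(t)$. Letting $n\to\infty$ and then $\delta\to0$ gives \eqref{eq:LL}. The Gibbs property passes to the limit, because $W(\varphi\ell)/W(\ell)$ is bounded and continuous and $\kappa_n\to0$.
\end{proof}

\section{From Gibbs measures to noncolliding walks}\label{sec:markov}

\begin{proposition}\label{prop:markov}
A Gibbs measure $\PP$ satisfying \eqref{eq:LL} is a two-sided walk of slope $\omega$.
\end{proposition}

By \eqref{eq:LL} and the Borel--Cantelli lemma, $\ell(t)\in\cX_\rho$ almost surely. The formula
\begin{equation}\label{eq:MOmega}
M_t(z)-\Omega=\int\frac{h_t(x)-\rho x-\mathrm{const}}{(x-z)^2}\,dx
\end{equation}
shows that $\Delta_t(z)\le C\eta^{-\mu}$ with probability at least $1-Ce^{-\eta}$. It remains to identify the law of a step given the past.

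\subsection{Most steps have the correct number of jumps}

The local law controls the number of jumps only on average over time. We need information on individual steps. Fix a small $\delta>0$; constants in this section may depend on it, except in expressions of the form $C\delta$. Say that step $t$ is \emph{bad} on $[x,x+n)$ if
\[
\Bigl|\frac\theta n\sum_{\ell_i(t)\in[x,x+n)}e_i(t)-\frac{\arg(1+\omega)}\pi\Bigr|>\delta.
\]

\begin{lemma}\label{lem:rows}
For all $x,t_0$ and $n\ge1$, with probability at least $1-Ce^{-n}$, at most $n^{1-\mu/2}$ of the steps $t_0\le t<t_0+n$ are bad on $[x,x+n)$.
\end{lemma}

\begin{proof}
Translate so that $(x,t_0)$ is within distance $1$ of the origin. Let $\mathcal A$ be the event that there are more bad steps. Fix the labels of $\ell$ at time $-Cn$, before all modifications below, so that $H-L_\omega$ is bounded at $(0,-Cn)$. Condition on $\ell_i-\theta i$ modulo $\Z$. Let $\ell'$ be an independent walk from Lemma~\ref{lem:profile}, with $\phi=L_\omega$, $R=Cn$ and $\eps=n^{-\mu}$.

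We first bound the probability of $\mathcal A$ for $\ell'$. By Lemma~\ref{lem:char}, outside an event of probability $e^{-cn^2}$ we have $|M'_t(y+\ii\delta^2n)-\Omega|\le\delta^2$ for all $|y|\le2n$ and $0\le t<n$. Under this condition, Lemma~\ref{lem:mean}(a), integrated over $y$, and Lemma~\ref{lem:mean}(c) show that step $t$ is bad with conditional probability at most $e^{-cn}$. Hence $\operatorname{Prob}(\ell'\in\mathcal A)\le\exp(-cn^{2-\mu/2})$ for large $n$.

Next we transfer this bound to $\ell$. Put $K=Cn^{1-\mu}$. Call a trajectory flat if it is within $K$ of
\[
a(i,t)=\frac{\theta i}\rho-t\,\frac{\arg(1+\omega)}{\arg\omega}
\]
for $|i|,|t|\le2C_3n$. Here $C_3$ is so large that for flat trajectories $\mathcal A$ is determined by the inner box $|i|,|t|\le C_3n$. The trajectory $\ell$ is flat with probability at least $1-Ce^{-n}$, and $\ell'$ is flat with probability at least $\frac12$.

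Let $\chi$ equal $K+1$ on the inner box and $-K-1$ outside its $CK$-neighborhood, with a small Lipschitz constant. Rounding $a\pm\chi$ down to the classes of $\ell_i$ modulo $\Z$ gives trajectories $\ell^\pm$. For flat $\ell$ and $\ell'$, the trajectory
\[
(\ell'\wedge\ell^+)\vee(\ell\wedge\ell^-)
\]
equals $\ell'$ in the inner box and $\ell$ near the boundary of the outer box. Extend it by $\ell$, and perform the same operation with $\ell,\ell'$ interchanged.

The transition layer has $O(nK)$ entries. Their changes take $\exp O(nK\log n)$ values, and for fixed changes the map on pairs is injective. The product of the weights changes by $\exp O(nK)$. By the Gibbs property,
\[
\PP(\ell\in\mathcal A,\ \ell\text{ flat})\le\exp\bigl(Cn^{2-\mu}\log n-cn^{2-\mu/2}\bigr).\qedhere
\]
\end{proof}

\subsection{Moving a defect into the future}

Fix the labels by the configuration at time $0$, and fix a label $j$. Let $F\ge0$ be a function of $(\ell(t))_{t\le0}$ and $(e_i(0))_{i\ne j}$ which vanishes unless $j$ is free at time $0$. We will prove
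\begin{equation}\label{eq:goal}
\E\bigl[F\,O_j;\ e_j(0)=0\bigr]\ge\E\bigl[F;\ e_j(0)=1\bigr].
\end{equation}

\emph{The defect in infinite volume.} In the notation of \eqref{eq:G}, for $z=x+\frac12+\ii r$ and $r\ge1$, a term-by-term expansion gives
\begin{equation}\label{eq:Gratio}
\log\frac{|G(z)|}{G(x)}=\sum_{e_i=1,\ 0<|\ell_i-x|\le r}\frac{\theta}{\ell_i-x}+O(1).
\end{equation}
There is a similar formula for $|\widetilde G(z)|/\widetilde G(x+1)$, with the sum over $e_i=0$ and the opposite sign. On $\cX_\rho$ both ratios are therefore $O(r^\rho)$, uniformly over truncations. Moreover,
\begin{equation}\label{eq:ImG}
\sum_i\frac{g_i}{|z-\ell_i|^2}=-\frac{\Im G(z)}r,\qquad \sum_i\frac{\tilde g_i}{|z-\ell_i|^2}=\frac{\Im\widetilde G(z)}r.
\end{equation}
So in Lemma~\ref{lem:defect}, given either $e$ or $e'$, the defect moves farther than $r$ with probability $O(r^{\rho-1})$. Hence both conditional laws and the identities \eqref{eq:ImG} pass to infinite volume, where $G$ and $\widetilde G$ are defined up to a common positive factor.

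\emph{The construction.} Let $R$ be large. Given $\ell$ with $j$ free and $e_j(0)=1$, we construct a random trajectory $\ell'$. It equals $\ell$ up to time $0$, and $e'(0)=e(0)-\one_j$. Suppose that $\ell'(t)=\ell(t)+\one_k$. Put $x=\ell_k(t)$ and $z=x+\frac12+\ii R$. Sample $e'$ from the coupling of Lemma~\ref{lem:defect} given $e=e(t)$. If the defect would move to particle $i$, \emph{intercept} the move with probability
\[
\frac{(x-\ell_i)(x+1-\ell_i)}{|z-\ell_i|^2}\,\alpha(e),\qquad
\alpha(e)=\exp\bigl(-\sqrt R\,(\mathsf d(e)-C_4\delta)_+\bigr).
\]
Here $\mathsf d(e)=|\arg G(z)+\arg(1+\omega)|$, and $C_4$ is chosen in the next subsection. Upon interception use $e'=e+\one_k$ instead, so that $\ell'$ agrees with $\ell$ from then on. Let $\mathsf P_\ell(\mathbf k)$ be the probability that the successive labels of the defect, up to its interception, form the finite sequence $\mathbf k$.

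There is a reverse construction, which starts from $\ell'$ with $e'_j(0)=0$. It samples $e$ given $e'$ from the same coupling, intercepts a move $(e,e')$ with the same probability, and in that case sets $e=e'-\one_k$. Denote its probabilities by $\mathsf P'_{\ell'}(\mathbf k)$.

We compare the weights of $\ell'$ and $\ell$ step by step, using \eqref{eq:nu}. Step $0$ gives the ratio $1/O_j$. At each intermediate step, the ratio equals the forward probability divided by the reverse one, since both are conditional laws of one coupling. At the last step the ratio is $\widetilde G(x+1)/G(x)$. Therefore, whenever $\mathsf P_\ell(\mathbf k)>0$,
\begin{equation}\label{eq:balance}
\frac{W(\ell')}{W(\ell)}\,O_j\,\mathsf P'_{\ell'}(\mathbf k)=\mathfrak r\,\mathsf P_\ell(\mathbf k),\qquad
\mathfrak r=\frac{\sum_i\alpha(e+\one_i)\,\tilde g_i\,|z-\ell_i|^{-2}}{\sum_i\alpha(e)\,g_i\,|z-\ell_i|^{-2}},
\end{equation}
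where $\mathfrak r$ is evaluated at the last step. For fixed $\mathbf k$, the map $\ell\mapsto\ell'$ is an injective finite modification which preserves $F$ and $O_j$. Use the Gibbs property, sum over $\mathbf k$, and note that $\sum_{\mathbf k}\mathsf P'_{\ell'}(\mathbf k)\le1$. This gives
\begin{equation}\label{eq:worm}
\E\bigl[FO_j;\ e_j(0)=0\bigr]\ge\E\Bigl[F\sum_{\mathbf k}\mathfrak r\,\mathsf P_\ell(\mathbf k);\ e_j(0)=1\Bigr].
\end{equation}

Changing one spin changes $\arg G(z)$ by $O(1/R)$. So by \eqref{eq:ImG},
\[
\mathfrak r=e^{O(R^{-1/2})}\,\frac{\Im\widetilde G(z)}{-\Im G(z)}.
\]
Also $\widetilde G(z)/G(z)=e^{M(z)+O(1/R)}$. Since $\Im(\omega(1+\overline\omega))=-\Im(1+\overline\omega)>0$, we conclude that for large $R$,
\begin{equation}\label{eq:ratio}
\mathfrak r\ge1-C\delta\qquad\text{if }\ |M(z)-\Omega|\le\delta\ \text{ and }\ \mathsf d(e)\le2C_4\delta.
\end{equation}

\subsection{The defect is intercepted at a typical step}

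We show that, with probability tending to one as $R\to\infty$, an interception occurs at which the conditions in \eqref{eq:ratio} hold. Put $r_0=\log^2R$ and $n=\lfloor R^{(1-\rho)/4}\rfloor$. Consider the region $|x|\le R^{C_5}$, $0\le t\le R^4$, where $C_5$ is large. With probability $1-o(1)$, the following hold at all integer centers in twice this region: the oscillation bound in \eqref{eq:LL} on all scales $r\ge r_0/2$, and the conclusion of Lemma~\ref{lem:rows}. Fix such a trajectory. By \eqref{eq:MOmega}, the condition on $M(z)$ in \eqref{eq:ratio} holds throughout the region.

The right side of \eqref{eq:Gratio} is at most $\log r_0+\rho\log(r/r_0)+C$ for $r\ge r_0$. So at each step the defect moves farther than $r$ with probability at most $C(r_0/r)^{1-\rho}$. This has two consequences. For large $C_5$, the defect leaves the region before time $R^4$ with probability $o(1)$. And in any $n$ consecutive steps it makes no move longer than $\sqrt R$, with conditional probability at least $\frac12$. In the latter case its total displacement is $o(R)$.

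Consider $n$ such steps, starting with the defect at $x_0$. The quantity $-\arg G(z)$ is the total angle under which the segments $[\ell_i-\theta,\ell_i]$ of the jumping particles are seen from $z$. Cut $[x_0-R/\delta,x_0+R/\delta]$ into intervals of length $n$. Then
\[
\mathsf d(e(t))\le C\delta+\frac{C'n}R\,\#\{\text{intervals on which step $t$ is bad}\},
\]
with $C'$ independent of $\delta$. So for a suitable $C_4$, independent of $\delta$, we have $\alpha=1$ at all but $O(n^{1-\mu/2})$ of these steps.

On the other hand, the defect stays on its particle as long as that particle keeps jumping. No particle jumps $r_0$ times in a row, since $H$ is constant along its path while $L_\omega(-1,1)\ne0$. So $e_k=0$ at $cn/r_0\gg n^{1-\mu/2}$ of the steps. Hence the defect reaches a step with $e_k=0$ and $\alpha=1$, unless it was intercepted earlier. By \eqref{eq:ImG} and \eqref{eq:Gratio}, the probability of interception at such a step is
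\[
\frac{-\Im G(z)}{R\,G(x)}\ge\frac{c\,|G(z)|}{R\,G(x)}\ge\frac c{R^2}.
\]
As $R^4/n\gg R^2$, interception occurs before time $R^4$ with probability $1-o(1)$. It occurs at a step with $\mathsf d(e)>2C_4\delta$ with probability at most $R^4e^{-C_4\delta\sqrt R}$.

Now use \eqref{eq:ratio} in \eqref{eq:worm}, and let $R\to\infty$ and then $\delta\to0$. This proves \eqref{eq:goal} for bounded $F$, and then for all $F\ge0$.

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
The reflection $\ell_i(t)\mapsto-\ell_{-i}(t)-t$ interchanges jumping and staying particles and preserves $w$. It maps $\PP$ to a Gibbs measure of slope $1/\overline\omega$, which satisfies \eqref{eq:LL} by Proposition~\ref{prop:law}. It replaces the odds \eqref{eq:odds} by their inverses. So \eqref{eq:goal} for the reflected measure, applied to $FO_j$, is the reverse of \eqref{eq:goal}.

Thus, given the past, $e(0)$ has the conditional odds \eqref{eq:odds}. By Lemma~\ref{lem:inf}, its conditional law is $\nu_{\ell(0)}$. The same argument applies at every time.
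\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:gibbs} and~\ref{thm:local}]
By Propositions~\ref{prop:law} and~\ref{prop:markov}, every limit point in Theorem~\ref{thm:local} is a Gibbs measure satisfying \eqref{eq:LL}, and is a two-sided walk of slope $\omega$. By Proposition~\ref{prop:unique}, all these limit points coincide with one law $\PP_\omega$. This law exists, because the walks of Lemma~\ref{lem:profile} with $\phi=L_\omega$ and $\eps=R^{-\mu}$ satisfy the hypotheses of Theorem~\ref{thm:local}. Applying that theorem to a constant sequence gives the uniqueness in Theorem~\ref{thm:gibbs}. Translation invariance follows from uniqueness.
\end{proof}

\section{Limit shapes and bulk asymptotics}\label{sec:shapes}

The measures \eqref{eq:domain} and \eqref{eq:mac} are $O(1/m)$-Gibbs in a macroscopic neighborhood of the observation point. Indeed, $\log([a]/a)$ has second derivative $O(m^{-2})$, so each factor of $W_{\mathsf t}$ is that of $W$ times $\exp O(m^{-2})$. A flip changes $O(m)$ factors. For \eqref{eq:mac}, the probability of a trajectory is $W_{\mathsf t}(\ell)\,\mathsf t^{\sum\ell_i(t)}$ times a function of its endpoints, by the same telescoping as in Section~\ref{sub:def}. This is the form in which the chain is given in \cite{Pet22}.

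By Theorem~\ref{thm:local}, it now suffices to show that all subsequential limits of $m^{-1}H(m\,\cdot)$ are differentiable at $(\xi,\tau)$ with gradient $\nabla L_\omega$, with a common bound on the remainder. We then take discs of radius $R_m$, with $R_m/m\to0$ slowly.

\subsection{Proof of Theorem~\ref{thm:domain}}

We use the large deviation principle of Guionnet--Huang \cite{GuH}, which in our notation says the following. Let $\fg$ be a limit of rescaled height functions on $\R\times[0,\tau_0]$ with $\fg(\cdot,0)=\fh_0(\cdot,0)$, or equivalently, a Lipschitz function with this initial value and with gradient in $\mathcal T$. Sum $\prod_tw(\ell(t),e(t))$ over all trajectories started from $\ell^0(0)$ whose rescaled height is within $\delta$ of $\fg$. As $m\to\infty$ and then $\delta\to0$, the upper and lower limits of $m^{-2}\log$ of this sum converge to
\[
\theta^{-1}\iint\sigma(\nabla\fg)+\bigl(\text{a term depending only on $\fg(\cdot,0)$ and $\fg(\cdot,\tau_0)$}\bigr).
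\]
Let $\mathsf Z(\fg,\delta)$ be the same sum with the volume weight of \eqref{eq:domain} included. For competitors $\fg$ in \eqref{eq:var}, its exponential rate is then $\theta^{-1}\mathcal E(\fg)+\mathrm{const}$.

Let $\fg$ be a competitor which is not a maximizer. We have
\[
\mathcal E(\fg\vee\fh)+\mathcal E(\fg\wedge\fh)=\mathcal E(\fg)+\mathcal E(\fh),
\]
so one of the terms on the left is less than $\mathcal E(\fh)$. Suppose it is the first; the other case is symmetric.

Take a trajectory $\ell$ of the ensemble \eqref{eq:domain} within $\delta$ of $\fg$, and a trajectory $\ell'$ counted in $\mathsf Z(\fh,\delta)$. Shift the labels of $\ell'$ to raise its height by $6\delta m+O(1)$, and translate it by at most $1$ so that it differs from $\ell$ by integers. Apply Lemma~\ref{lem:swap} with $U=m\{\fg>\fh\}$ and $K=\delta m$, and undo the shifts. The new $\ell$ belongs to the ensemble. The new $\ell'$ has the same endpoints as before, and is within $C\delta$ of $\fg\vee\fh$. The total volume is preserved, and $W_{\mathsf t}/W=\exp O(m)$. The number of pairs $(k,J_k)$ and the change of weight are $e^{o(m^2)}$. Hence for small $\delta$ and large $m$,
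\[
\operatorname{Prob}\bigl(\|m^{-1}H(m\,\cdot)-\fg\|_\infty<\delta\bigr)\le e^{o(m^2)}\,\frac{\mathsf Z(\fg\vee\fh,C\delta)}{\mathsf Z(\fh,\delta)}\le e^{-cm^2}.
\]

So every subsequential limit of the height function is almost surely a maximizer. The entropy $\sigma$ is concave on $\mathcal T$ and strictly concave in its interior \cite{CKP}. Hence all maximizers have gradient $\nabla\fh$ near a liquid point.\qed

\subsection{Proof of Theorem~\ref{thm:mac}}\label{sub:macproof}

The operator $f(X)\mapsto X^{-1}\bigl(f(X)+(X-1)f(\mathsf qX)\bigr)$ is triangular on polynomials, with eigenvalues $\mathsf q^k$. So the quantities \eqref{eq:mac} sum to $1$ for any number of distinct nonzero complex variables $X_i$. For fixed $Z\in\HH$, put
\[
\mathsf Y(Z)=(Z-1)\prod_i\frac{\mathsf qZ-X_i}{Z-X_i},\qquad \mathsf G(Z)=\prod_i\frac{Z-\mathsf q^{e_i}X_i}{Z-X_i}.
\]
Both are bounded, $\Im\mathsf Y(Z)\ge c$, and $\mathsf G(\mathsf qZ)=\mathsf G(Z)+O(1/m)$. Apply the sum-to-one identity with the extra variable $Z$, and then with the two extra variables $Z,\overline Z$. For $\psi=\mathsf G(1+\mathsf Y)/(\mathsf q^mZ)$ this gives
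\[
\E\psi=1+O(1/m),\qquad \E|\psi|^2=1+O(1/m),
\]
conditionally on the current configuration. So $\E|\psi-1|^2=O(1/m)$ at every step.

Let $\fh$ be a subsequential limit of the height function, possibly random. Define $\cY_\tau$ by \eqref{eq:Y0} with $\fh(\cdot,\tau)$ in place of $\fh_0$. We have
\[
\log\mathsf G=\frac{\gamma\theta}m\sum_i\frac{e_iX_i}{Z-X_i}+O(1/m).
\]
Summing over time, we find that almost surely, for all $\tau$ and $Z\in\HH$,
\begin{equation}\label{eq:hydro}
\gamma\,\partial_\tau\int\frac{e^{\gamma x}\bigl(\fh(x,\tau)-\fh_0(x)\bigr)}{Z-e^{\gamma x}}\,dx=\log\frac{e^{-\gamma\theta}Z}{1+\cY_\tau(Z)}.
\end{equation}
Apply $-Z\partial_Z$ and integrate by parts. This yields the complex Burgers equation
\[
\gamma^{-1}\partial_\tau\log\cY=Z\partial_Z\log(1+\cY)-1.
\]
Along its characteristics, $e^{\gamma\tau}\cY$ and $Z/(1+\cY)$ are constant. For $Z,\omega'\in\HH$, the curve $s\mapsto Z\,\frac{1+e^{\gamma(\tau'-s)}\omega'}{1+\omega'}$, $0\le s\le\tau'$, has decreasing argument. If it starts at a point of $\HH$ where $\cY_0=e^{\gamma\tau'}\omega'$, then it is a characteristic lying in $\HH$, and so $\cY_{\tau'}(Z)=\omega'$.

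Equation \eqref{eq:omega} is not an identity in $\omega$, as its right side is unbounded near $\omega=-1$. By Rouch\'e's theorem, its root persists under small changes of $\tau$ and small complex changes of $e^{\gamma\xi}$. Therefore $\cY_{\tau'}(Z)\to\omega$ as $(\tau',Z)\to(\tau,e^{\gamma\xi})$ with $Z\in\HH$, at a deterministic rate. Finally, Stieltjes inversion in \eqref{eq:Y0} and \eqref{eq:hydro} gives, for almost all $x>0$ and $\tau'>0$,
\[
\nabla\fh(x,\tau')=\pi^{-1}\bigl(\arg\cY,\ \arg(1+\cY)\bigr),\qquad \cY=\cY_{\tau'}(e^{\gamma x}+\ii0).
\]
So $\fh$ is differentiable at $(\xi,\tau)$ with gradient $\nabla L_\omega$, with a deterministic bound on the remainder.\qed

\end{document}
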